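\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newcommand{\F}{\mathcal F}
\newcommand{\hF}{\hat{\mathcal F}}
\newcommand{\W}{\mathcal W}
\newcommand{\hW}{\hat{\mathcal W}}
\newcommand{\E}{\mathcal E}
\newcommand{\bk}{\mathbf k}
\newcommand{\bq}{\mathbf q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}

\begin{document}

\noindent{\LARGE\bf Quasiclassical conformal blocks and exact\\[1mm] connection formulas for Heun equations}
\vspace{0.6cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the Trieste formula, which expresses the connection matrix of the Heun equation through the quasiclassical Virasoro conformal block. It is obtained as an identity between analytic functions, for any number of Fuchsian singular points and for every pair of them, and also for the confluent and reduced confluent Heun equations. The main step is an analytic form of Zamolodchikov's conjecture on the sphere: the linear multipoint block converges and has no zeros in a polydisc independent of $b$, and $b^2\ln\F$ converges there uniformly as $b\to0$. The limit generates the accessory parameters.
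\end{abstract}

\section{Introduction}

The Heun equation is the first member of the family of Fuchsian equations
\begin{equation}\label{ode}
\psi''+\left[\sum_{k=0}^{d+1}\frac{\delta_k}{(z-t_k)^2}+\frac{\delta_\infty-\sum_{k=0}^{d+1}\delta_k}{z(z-1)}+\sum_{k=2}^{d+1}\frac{(t_k-1)\,\E_k}{z(z-1)(z-t_k)}\right]\psi=0,\qquad \delta_k=\tfrac14-\theta_k^2,
\end{equation}
with $n=d+3\ge4$ singular points $t_0=0,t_1=1,t_2,\dots,t_{d+1},\infty$ and $d$ accessory parameters $\E_k$. Conformal field theory makes three predictions about it. According to Zamolodchikov \cite{Z}, the $n$-point Virasoro block behaves as $\exp(b^{-2}\W)$ in the quasiclassical limit $b\to0$. Next, the derivatives of $\W$ with respect to the $t_k$ should be the accessory parameters at fixed composite monodromy \cite{Z,LLNZ}. Finally, Bonelli, Iossa, Panea Lichtig and Tanzini \cite{BILT} found that the derivatives of $\W$ with respect to the $\theta_k$ should give the connection matrices. Related statements on monodromy appear in \cite{NRS,T,JN}.

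Lisovyy and Naidiuk \cite{LN} formulated the last prediction for general $n$ and named it the Trieste formula. For $n=4$ they represented the connection coefficients by continued fractions. This let them verify the formula to third order for the Heun equation and to fifth order for its reduced confluent version.

The first prediction has since received more attention than the other two. As a statement on formal series, it was treated in \cite{BDK} for four points and in \cite{GH} for arbitrary channels and genus. Convergence of the limiting four-point series is the subject of \cite{Men}. Convergence of blocks at fixed $b$ is studied in \cite{FM,ABT,LeF}, but this does not control $b^2\ln\F$ as $b\to0$. To our knowledge, an analytic limit theorem is available only for the one-punctured torus \cite{DGP}. The second prediction is still checked order by order in the recent work \cite{INS}.

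The aim of this paper is to prove all three predictions in analytic form and for all $n$. Write $\hbar=b^2$ and
\[
c=13+6(\hbar+\hbar^{-1}),\qquad \Delta(\theta)=\frac{(1+\hbar)^2-4\theta^2}{4\hbar}.
\]
We use the block in the linear (comb) channel, with external momenta $\theta_0,\dots,\theta_{d+1},\theta_\infty$ and internal momenta $\sigma_1,\dots,\sigma_d$. With the conventions $\sigma_0=\theta_0$, $\sigma_{d+1}=\theta_\infty$ and $q_j=t_j/t_{j+1}$, it has the form
\begin{equation}\label{block}
\F=\F_{\rm 3pt}\,\hF(\bq),\qquad \F_{\rm 3pt}=\prod_{j=1}^{d+1}t_j^{\Delta(\sigma_j)-\Delta(\sigma_{j-1})-\Delta(\theta_j)},\qquad \hF\in1+\sum_{j=1}^dq_j\,\mathbb C[[\bq]].
\end{equation}
The coefficients of $\hF$ have poles at $2\sigma_j=\pm(r+s\hbar)$ with integers $r,s\ge1$. Our main results are as follows.

\begin{thm}\label{A}
There are power series $\hW_0(\bq),\hW_1(\bq),\dots$, with coefficients polynomial in $\theta$ and rational in $\sigma$, which have the following property. Let $\gamma,M>0$, and let $(\theta,\sigma)$ range over a compact set on which $2\sigma_j\notin\Z\setminus\{0\}$ for $1\le j\le d$. Then there exist $q_*,C>0$ such that all $\hW_l$ converge in the polydisc $|q_j|\le q_*$, and whenever
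\begin{equation}\label{adm}
0<|\hbar|\le1,\qquad|\arg\hbar|\le\pi-\gamma,\qquad |2\sigma_j\pm(r+s\hbar)|\ge e^{-M/|\hbar|}\quad(1\le j\le d;\ r,s\ge1),
\end{equation}
the series $\hF$ converges in this polydisc, has no zeros there, and satisfies
\begin{equation}\label{gevrey}
\Bigl|\hbar\ln\hF-\sum_{l<L}\hbar^l\,\hW_l\Bigr|\le C^{L+1}L!\,|\hbar|^L,\qquad L=0,1,2,\dots
\end{equation}
If all $|\operatorname{Re}\sigma_j|<\frac12$, then for small $\bq$ and small $\hbar>0$ the function $\hbar\ln\hF$ is the Borel sum of $\sum_l\hbar^l\hW_l$.
\end{thm}

For real $b$, the last condition in \eqref{adm} holds automatically for large $M$ unless some $\sigma_j$ is real with $|\sigma_j|>\frac12$. In that case it removes only exponentially small neighborhoods of the poles. The quasiclassical block is the analytic function
\[
\W=\lim_{\hbar\to0}\hbar\ln\F=\sum_{j=1}^{d+1}\left(\theta_j^2+\sigma_{j-1}^2-\sigma_j^2-\tfrac14\right)\ln t_j+\hW_0(\bq).
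\]

Collect the normalized Frobenius solutions of \eqref{ode} into columns $\psi^{[k]}=(\psi^{[k]}_+,\psi^{[k]}_-)^T$, where
\[
\psi^{[0]}_\ep\sim z^{\frac12-\ep\theta_0},\qquad\psi^{[j]}_\ep\sim(t_j-z)^{\frac12-\ep\theta_j},\qquad\psi^{[\infty]}_\ep\sim z^{\frac12-\ep\theta_\infty}
\]
at the respective points. For $1=t_1<t_2<\cdots$ we take principal branches and continue the solutions through the upper half-plane. Other $t$ are reached by deformation. Put
\[
\mathsf F(\alpha,\theta,\beta)=\frac{\Gamma(1-2\alpha)\Gamma(2\theta)}{\Gamma(\frac12+\theta-\alpha+\beta)\Gamma(\frac12+\theta-\alpha-\beta)},\qquad
\mathsf T(y)=\begin{pmatrix}e^{-y/2}&0\\0&e^{y/2}\end{pmatrix},
\]
and define $2\times2$ matrices
\[
(\mathsf F_j)_{\ep\ep'}=\mathsf F(\ep\sigma_{j-1},\ep'\theta_j,\sigma_j),\quad
(\mathsf G_j)_{\ep\ep'}=e^{i\pi(\ep'\sigma_j-\ep\sigma_{j-1})}\,\mathsf F(\ep\sigma_{j-1},-\ep'\sigma_j,\theta_j),\quad
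\mathsf T_j=\mathsf T(\partial_{\sigma_j}\W).
\]

\begin{thm}\label{B}
Let $2\sigma_1,\dots,2\sigma_d\notin\Z$, let $\bq$ be small, and set $\E_k=t_k\,\partial\W/\partial t_k$ in \eqref{ode}.

{\rm(i)} The monodromy around the annulus $|t_j|<|z|<|t_{j+1}|$ has eigenvalues $-e^{\pm2\pi i\sigma_j}$, for $1\le j\le d$.

{\rm(ii)} If all $2\theta_k\notin\Z$, then
\begin{equation}\label{conn}
\begin{aligned}
\psi^{[0]}&=\mathsf T_0\mathsf G_1\mathsf T_1\cdots\mathsf G_{j-1}\mathsf T_{j-1}\,\mathsf F_j\,\mathsf T(-\partial_{\theta_j}\W)\,\psi^{[j]},\qquad 1\le j\le d+1,\\
\psi^{[0]}&=\mathsf T_0\mathsf G_1\mathsf T_1\cdots\mathsf G_{d+1}\mathsf T_{d+1}\,\psi^{[\infty]}.
\end{aligned}
\end{equation}
The case $j=1$, which needs only $2\theta_0,2\theta_1\notin\Z$, is the Trieste formula
\begin{equation}\label{trieste}
\psi^{[0]}_\ep=\sum_{\ep'=\pm}\mathsf F(\ep\theta_0,\ep'\theta_1,\sigma_1)\exp\Bigl(\frac{\ep'}2\frac{\partial\W}{\partial\theta_1}-\frac\ep2\frac{\partial\W}{\partial\theta_0}\Bigr)\psi^{[1]}_{\ep'}.
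\end{equation}
\end{thm}

The smallness of $\bq$ is removed by the next statement.

\begin{thm}\label{C}
For almost every $(t,\E,\theta)$, with no restriction on the positions of the singular points, there is a branch of the analytic continuation of $\W(t,\sigma,\theta)$ and a value of $\sigma$ at which $\E_k=t_k\,\partial\W/\partial t_k$ and the conclusions of Theorem~\ref{B} hold. Loops and paths are deformed together with $t$.
\end{thm}

The paper is organized as follows. Section~\ref{s2} collects the algebraic facts, including a precise form of the fusion of a degenerate field. Section~\ref{s3} contains the main new ingredient, a bound on the coefficients of $\hbar\ln\hF$ that is uniform in $\hbar$, and the proof of Theorem~\ref{A}. In Section~\ref{s4} we use it to make the CFT argument of \cite{BILT} and \cite[Section 2]{LN} rigorous. There we also treat the confluent equations (Theorem~\ref{D}) and show that the polydisc of Theorem~\ref{A} cannot be chosen independently of $\sigma$. Section~\ref{s5} lists what remains open.

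\section{Conformal blocks and fusion}\label{s2}

In this section the parameters are generic and $t_1$ is kept as a variable. The resulting identities between coefficients are rational in the parameters, so they extend by continuity.

\subsection{Definitions and poles}

Let $M_\alpha$ be the Verma module with highest weight $\Delta(\alpha)$ and highest weight vector $|\alpha\rangle$. The vertex operator $V_\theta(t)$ from $M_\alpha$ to the completion of $M_\beta$ is uniquely determined by
\[
[L_m,V_\theta(t)]=\bigl(t^{m+1}\partial_t+(m+1)\Delta(\theta)t^m\bigr)V_\theta(t),\qquad\langle\beta|V_\theta(t)|\alpha\rangle=t^{\Delta(\beta)-\Delta(\alpha)-\Delta(\theta)}.
\]
The block \eqref{block} is
\[
\F=\langle\theta_\infty|V_{\theta_{d+1}}(t_{d+1})\cdots V_{\theta_1}(t_1)|\theta_0\rangle,
\]
where $V_{\theta_j}$ acts from $M_{\sigma_{j-1}}$ to $M_{\sigma_j}$. The coefficient of $\bq^\bk$ in $\hF$ is a contraction of matrix elements of the $V_{\theta_j}(1)$, which are polynomial in the weights and $c$, with the inverse Gram matrices of the $M_{\sigma_j}$ at levels $k_j$. Write
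\[
\hbar\ln\hF=\sum_{\bk\ne0}w_\bk\,\bq^\bk .
\]

\begin{lemma}\label{poles}
Let $N=|\bk|=k_1+\dots+k_d$. Then
$w_\bk\prod_{j=1}^d\prod_{rs\le N}\bigl(4\sigma_j^2-(r+s\hbar)^2\bigr)^{\lfloor N/rs\rfloor}$
is a polynomial in $\theta,\sigma,\hbar^{\pm1}$.
\end{lemma}

\begin{proof}
By the Kac formula \cite{KR}, the Gram determinant at level $k$ is a nonzero constant times $\prod_{rs\le k}(\Delta-\Delta_{rs})^{p(k-rs)}$. Here $\Delta_{rs}=\Delta(\frac{r+s\hbar}2)$ and $p$ counts partitions. For generic $\hbar$ the $\Delta_{rs}$ are distinct. At $\Delta=\Delta_{rs}$, the descendants of the singular vector of level $rs$ span a subspace of dimension $p(k-rs)$ in the kernel of the Gram matrix. This equals the order of vanishing of the determinant, so the inverse matrix has at most a simple pole.

The coefficient of $\bq^\bk$ in $\ln\hF$ is a linear combination of products of coefficients of $\hF$ whose multi-indices add up to $\bk$. In each product, at most $N/rs$ factors have $j$-th index $\ge rs$.
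\end{proof}

\subsection{Degenerate field}

Let $\Phi(z)=V_{\frac12+\hbar}(z)$. Its weight is $\Delta_*=-\frac12-\frac34\hbar$, and
\begin{equation}\label{shift}
\Delta(\theta+\tfrac{\ep\hbar}2)-\Delta(\theta)-\Delta_*=\tfrac{1+\hbar}2-\ep\theta,\qquad\ep=\pm.
\end{equation}
Insert $\Phi(z)$ anywhere in the product defining $\F$, between two modules whose momenta differ by $\pm\hbar/2$. The resulting block $\Psi$ satisfies the BPZ equation \cite{BPZ}
\begin{equation}\label{bpz}
\left[\vartheta^2-(1+\hbar)\vartheta+\hbar\Delta(\theta_0)+\sum_{k=1}^{d+1}\left(\frac{z}{z-t_k}\,\hbar t_k\partial_{t_k}+\frac{\hbar\Delta(\theta_k)\,z^2}{(z-t_k)^2}\right)\right]\Psi=0,\qquad\vartheta=z\partial_z,
\end{equation}
where the rational functions are expanded according to the order of the operators.

Fix $j\in\{1,\dots,d+1\}$. Abbreviate $(\alpha,\theta,\beta)=(\sigma_{j-1},\theta_j,\sigma_j)$, $t=t_j$, $x=z/t$, and put $h=\Delta(\beta)-\Delta(\alpha)-\Delta(\theta)-\Delta_*$. The functions $\langle\beta|V_\theta(t)\Phi(z)|\alpha\rangle$ and $\langle\beta|\Phi(z)V_\theta(t)|\alpha\rangle$ have the form $t^h\phi(x)$. For them \eqref{bpz} becomes the hypergeometric equation
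\begin{equation}\label{hyp}
Y^2\phi=\bigl[(2+2\hbar)x-1-\hbar\bigr]Y\phi-\hbar\bigl[\Delta(\alpha)(x-1)^2+hx(x-1)+\Delta(\theta)x^2\bigr]\phi,\qquad Y=x(x-1)\partial_x.
\end{equation}
Its normalized Frobenius solutions at $x=0,1,\infty$ are
\[
\phi^0_\ep\sim x^{\frac{1+\hbar}2-\ep\alpha},\qquad\phi^1_\ep\sim(1-x)^{\frac{1+\hbar}2-\ep\theta},\qquad\phi^\infty_\ep\sim x^{\frac12+\hbar-\ep\beta}.
\]

The next lemma is the locality of fusion used in \cite{LN}, together with a bound on degrees that will be essential. For $n=4$, a representation of this type through a hypergeometric function and its derivative appears in \cite{PoPo}.

\begin{lemma}\label{fusion}
Set $k_0=k_{d+1}=0$. There are series $A=\sum_\bk A_\bk(x)\bq^\bk$ and $B=\sum_\bk B_\bk(x)\bq^\bk$, with $A_0=1$ and
\begin{equation}\label{support}
A_\bk\in\operatorname{span}\{x^p:-k_{j-1}\le p\le k_j\},\qquad B_\bk\in\operatorname{span}\{x^p:-k_{j-1}<p\le k_j\},
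\end{equation}
such that the linear map
\begin{equation}\label{AB}
\phi\mapsto\Psi_j[\phi]=\F_{\rm3pt}\,t_j^{-\Delta_*}\bigl(A\phi+B\,(x-1)\phi'\bigr)
\end{equation}
on solutions of \eqref{hyp} has the following properties, order by order in $\bq$.
\begin{itemize}
\item[\rm(a)] $\Psi_j[\phi^0_\ep]$ is the block with $V_{\theta_j}(t_j)$ replaced by $V_{\theta_j}(t_j)\Phi(z)$, with intermediate momentum $\sigma_{j-1}+\frac{\ep\hbar}2$.
\item[\rm(b)] $\Psi_j[\phi^\infty_\ep]$ is the block with $V_{\theta_j}(t_j)$ replaced by $\Phi(z)V_{\theta_j}(t_j)$, with intermediate momentum $\sigma_j-\frac{\ep\hbar}2$.
\item[\rm(c)] $\Psi_j[\phi^1_\ep]=(t_j-z)^{\frac{1+\hbar}2-\ep\theta_j}\bigl(\F|_{\theta_j\to\theta_j+\ep\hbar/2}+O(z-t_j)\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
For either order of the two operators, commuting their product with $L_m$ amounts to applying
\[
\ell_m=z^{m+1}\partial_z+t^{m+1}\partial_t+(m+1)\bigl(\Delta_*z^m+\Delta(\theta)t^m\bigr).
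\]
Consider a matrix element of the product between basis vectors of level $k_{j-1}$ in $M_\alpha$ and level $k_j$ in $M_\beta$. Commute the Virasoro generators through, first those on the left and then those on the right. The result is $\mathcal D(t^h\phi)$, where $\mathcal D$ is a linear combination of products of the $\ell_m$ with coefficients depending only on $c,\Delta(\alpha),\Delta(\beta)$. In each product, the positive indices add up to at most $k_j$, the negative ones to at least $-k_{j-1}$, and all of them to $k_j-k_{j-1}$.

Define $\Psi_j[\phi]$ by substituting $\mathcal D(t^h\phi)$ for the matrix elements of $V_{\theta_j}$ in $\F$. Then (a) and (b) follow from \eqref{shift}.

To obtain the form \eqref{AB}, note that
\[
\ell_m\,t^{h'}f(x)=t^{h'+m}\Bigl[\frac{x^m-1}{x-1}\,Y+(m+1)\bigl(\Delta_*x^m+\Delta(\theta)\bigr)+h'\Bigr]f(x).
\]
Let $\mathcal M[a,e]$ be the span of the expressions $x^p\phi$ with $a\le p\le e$ and $x^{p-1}Y\phi$ with $a<p\le e$. By \eqref{hyp}, $Y$ maps $\mathcal M[a,e]$ to $\mathcal M[a,e+1]$. Hence the operator in brackets maps it to $\mathcal M[a,e+m]$ if $m>0$, and to $\mathcal M[a+m,e]$ if $m<0$. Starting from $\phi\in\mathcal M[0,0]$ we get \eqref{support} and \eqref{AB}.

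For (c), let $a=\frac{1+\hbar}2-\ep\theta$ and let $g(z,t)$ be analytic at $z=t$. Then $\ell_m[(t-z)^ag]=(t-z)^a\tilde g$, where $\tilde g$ is analytic and
\[
\tilde g(t,t)=\Bigl[t^{m+1}\frac{d}{dt}+(m+1)\bigl(\Delta(\theta)+\Delta_*+a\bigr)t^m\Bigr]g(t,t).
\]
By \eqref{shift}, this is the commutation rule of $V_{\theta+\ep\hbar/2}(t)$. The leading coefficient of $t^h\phi^1_\ep$ is $t^{h-a}=\langle\beta|V_{\theta+\ep\hbar/2}(t)|\alpha\rangle$. So the leading coefficients of the $\mathcal D(t^h\phi^1_\ep)$ are the matrix elements of this operator.
\end{proof}

\section{Quasiclassical limit}\label{s3}

\subsection{A uniform estimate}

Fix $K\ge1$. For $N\ge1$ and $0<\kappa\le\frac12$, let $\Omega_N(\kappa)$ be the set of parameters with $0<|\hbar|\le1$, all momenta bounded by $K$, and
\begin{equation}\label{omega}
|k(k+2\sigma_j)+\hbar m|\ge\kappa\,(k^2+|\hbar|m)\qquad\text{for all }1\le j\le d,\quad k\in\Z\setminus\{0\},\quad0\le m\le N.
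\end{equation}
Taking $k=\pm r$ and $m=rs$, we see from Lemma~\ref{poles} that the $w_\bk$ with $|\bk|\le N$ have no poles on $\Omega_N(\kappa)$.

\begin{prop}\label{main}
There is $P=P(n,K)$ such that $|w_\bk|\le\kappa^{-P|\bk|}$ on $\Omega_{|\bk|}(\kappa)$, for all $\bk$ and $\kappa$.
\end{prop}

The proof is by induction on $d$ and occupies the rest of this subsection. For $d=0$ we have $\hF=1$. For $d\ge1$ we place $\Phi$ on the first internal edge and treat \eqref{bpz} as a Cauchy problem whose initial datum is a block with $n-1$ points. Lemma~\ref{fusion} then removes the degenerate field.

Fix $N$ and a point of $\Omega_N(\kappa)$. The letter $C$ will denote quantities $\ge1$ bounded by a power of $1/\kappa$ whose exponent depends only on $n$ and $K$.

We first make two reductions. If $|\sigma_1|<\kappa/8$, then \eqref{omega} holds with $\kappa/2$ when $\sigma_1$ is moved anywhere in the disc of radius $\kappa/8$ about $0$. By the maximum principle, we may therefore assume $|\sigma_1|\ge1/C$. Also, \eqref{omega} holds with $\kappa/2$ at all nearby points, so by continuity we may assume the parameters generic.

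Let $u=t_1/z$ and $v=z/t_2$, so that $q_1=uv$, and let $\bq'=(q_2,\dots,q_d)$. We work with power series in $u,v,\bq'$ modulo all monomials whose total degree in $v,\bq'$ exceeds $N$. Call a series \emph{tame} if its coefficients of total degree $e$ are bounded by $C^{e+1}$. By the usual majorant estimates, tameness is preserved by sums, products and the Euler operators $D_\xi=\xi\partial_\xi$. It is also preserved by inversion if the constant term has modulus at least $1/C$, and by the logarithm if the constant term is $1$. We write $\langle f\rangle$ for the part of $f$ containing equal powers of $u$ and $v$.

Put $a_\ep=\frac12+\hbar-\ep\sigma_1$ and write
\[
\Psi_1[\phi^\infty_\ep]=\F_{\rm3pt}\,t_1^{-\Delta_*}(z/t_1)^{a_\ep}\,\hat\Psi_\ep(u,v,\bq').
\]
By Lemma~\ref{fusion}(b), $\hat\Psi_\ep$ is a power series. Its value $\hat\Psi_\ep(0,0,\bq')=\hF'(\bq')$ is the block with $n-1$ points in which $t_1$ is omitted and the momentum at $0$ is $\sigma_1$. By the induction hypothesis, $\hbar\ln\hF'$ is tame. There is a unique factorization
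\[
\hat\Psi_\ep=Z_\ep\,(1+\chi_\ep),\qquad Z_\ep=\langle\hat\Psi_\ep\rangle=\hF'\,e^{S_\ep/\hbar},
\]
in which $\langle\chi_\ep\rangle=0$, and $S_\ep=\langle S_\ep\rangle$ is divisible by $uv$.

\begin{lemma}\label{cauchy}
The series $S_\ep$ and $\chi_\ep$ are tame.
\end{lemma}

\begin{proof}
We drop the index $\ep$ on $S$, $\chi$ and $\hat\Psi$. On $\hat\Psi$, the operators $\vartheta$ and $t_1\partial_{t_1}$ act as
\[
a_\ep+D_v-D_u\qquad\text{and}\qquad\Delta(\sigma_1-\tfrac{\ep\hbar}2)-\Delta(\theta_0)-\Delta(\theta_1)+D_u.
\]
For $k\ge2$, the operator $\hbar t_k\partial_{t_k}$ acts as a bounded constant plus $\hbar$ times a fixed combination of Euler operators. Moreover $\frac z{z-t_1}=\frac1{1-u}$, and $\frac z{z-t_k}=-\frac{v_k}{1-v_k}$ with $v_k=vq_2\cdots q_{k-1}$. Hence \eqref{bpz} becomes
\[
\Bigl[H+R_0+\hbar\sum_\xi R_\xi D_\xi\Bigr]\hat\Psi=0,\qquad H=(D_v-D_u)(D_v-D_u-2\ep\sigma_1)+\hbar D_v.
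\]
Here $\xi$ runs over $u,v,q_2,\dots,q_d$, and $R_0,R_\xi$ are tame series in the ideal $(u,v)$. Set $X=H\chi+D_vS$ and $\tilde R_0=R_0+\sum_\xi R_\xi D_\xi(\hbar\ln\hF')$. The series $\tilde R_0$ is again tame and lies in $(u,v)$. Dividing the equation by $Z_\ep$ gives
\begin{equation}\label{X}
X=-\chi\,D_vS-\Bigl(\tilde R_0+\sum_\xi R_\xi D_\xi S\Bigr)(1+\chi)-\hbar\sum_\xi R_\xi D_\xi\chi .
\end{equation}

The operator $H$ does not control derivatives in $\bq'$. We compensate for this with a norm of the kind used in the Cauchy--Kovalevskaya theorem. Give a monomial of degree $i$ in $u,v$ and degree $e$ in $\bq'$ the weight
\[
\rho^{i+e}\Big/\binom{i+e}{i},
\]
and let $\|\cdot\|$ be the weighted $\ell^1$ norm. It is submultiplicative, because $\binom{i+e}{i}\binom{i'+e'}{i'}\le\binom{i+i'+e+e'}{i+i'}$.

On such a monomial, $D_\xi$ has eigenvalue at most $i+e$, while multiplication by $u$ or $v$ multiplies the weight by $\rho\frac{i+1}{i+e+1}$. With $D=D_u+D_v$, it follows that
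\[
\|uD_\xi f\|,\ \|vD_\xi f\|\le2\rho\,\|Df\|\qquad\text{for }f\in(u,v).
\]
Each of $\tilde R_0,R_\xi$ has the form $uR'+vR''$ with $\|R'\|,\|R''\|\le C$, provided $\rho\le1/C$. Therefore
\begin{equation}\label{e1}
\|\tilde R_0\|\le C\rho,\qquad\|R_\xi D_\xi f\|\le C\rho\,\|Df\|\quad\text{for }f\in(u,v).
\end{equation}

On a monomial containing $u^av^m$ with $k=m-a\ne0$, the eigenvalue of $H$ is $k(k-2\ep\sigma_1)+\hbar m$. Since $1+|\hbar|(a+m)\le2(k^2+|\hbar|m)$, condition \eqref{omega} bounds $\|\chi\|+|\hbar|\,\|D\chi\|$ by $\frac2\kappa\|H\chi\|$. The series $H\chi$ and $D_vS=\frac12DS$ have no monomials in common. Thus
\begin{equation}\label{e2}
\|\chi\|+|\hbar|\,\|D\chi\|+\|DS\|\le C\|X\|,
\end{equation}
and the same holds after truncation in the degree in $u,v$.

Let $x_L$ be the norm of the part of $X$ of degree $\le L$ in $u,v$, so that $x_0=0$. The corresponding part of the right side of \eqref{X} involves only terms of $\chi$ and $S$ of degree $<L$. By \eqref{e1} and \eqref{e2},
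\[
x_L\le Cx_{L-1}^2+C\rho\,(1+x_{L-1})^2,
\]
with $C$ independent of $\rho$ and $L$. Enlarging $C$ if necessary, take $\rho=1/(16C^2)$. Induction gives $x_L\le1/(2C)$ for all $L$. Every weight is at least $(\rho/2)^{i+e}$, so \eqref{e2} shows that $\chi$ and $S$ are tame.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{main}]
Take $j=1$ in Lemma~\ref{fusion}, so that $x=1/u$. By \eqref{support}, $A$ and $B$ are power series in $u,v,\bq'$, and $\langle B\rangle=0$. Write $\phi^\infty_\ep=x^{a_\ep}g_\ep(u)$ and $\tilde g_\ep=(1-u)(a_\ep-D_u)g_\ep$. Then \eqref{AB} reads $\hat\Psi_\ep=Ag_\ep+B\tilde g_\ep$, whence
\begin{equation}\label{solve}
A=\frac{\tilde g_-\hat\Psi_+-\tilde g_+\hat\Psi_-}{\varpi},\qquad B=\frac{g_+\hat\Psi_--g_-\hat\Psi_+}{\varpi},\qquad\varpi=g_+\tilde g_--g_-\tilde g_+=2\sigma_1+O(u).
\end{equation}
Since $g_\ep=1+\chi_\ep(u,0,0)$, the series $g_\ep$, $\tilde g_\ep$ and $1/\varpi$ are tame. The condition $\langle B\rangle=0$ means that
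\[
Z_-\,\bigl\langle g_+(1+\chi_-)/\varpi\bigr\rangle=Z_+\,\bigl\langle g_-(1+\chi_+)/\varpi\bigr\rangle .
\]
Both brackets are tame with constant term $1/(2\sigma_1)$. Hence $Z_-/Z_+$ is tame, and by \eqref{solve} so are $A/Z_+$ and $B/Z_+$.

Now take the leading term of $\Psi_1[\phi^0_+]$ as $z\to0$. Comparing Lemma~\ref{fusion}(a) with \eqref{AB}, we obtain
\[
\hF\big|_{\theta_0\to\theta_0+\hbar/2}=\langle A\rangle-\bigl(\tfrac{1+\hbar}2-\theta_0\bigr)\langle uB\rangle=Z_+G,
\]
where $G$ is tame with constant term $1$. Therefore
\[
\hbar\ln\hF\big|_{\theta_0\to\theta_0+\hbar/2}=\hbar\ln\hF'+S_++\hbar\ln G
\]
is tame. The argument used nothing about $\theta_0$ except a bound, so it may be applied with $\theta_0-\hbar/2$ in place of $\theta_0$. A monomial $\bq^\bk$ with $|\bk|=N$ survives in our quotient and has total degree at most $2N$. Thus $|w_\bk|\le C^{2N+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

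From now on, constants depend only on $n$, $\gamma$, $M$ and the compact set of momenta. Let $N=|\bk|$. Choose $\eta\in(0,\frac12]$ such that $\operatorname{dist}(2\sigma_j,\Z\setminus\{0\})\ge2\eta$ on the compact set. We estimate $w_\bk$ in two regions.

\emph{Very small $\hbar$.} There is $c_1\in(0,1]$ with $|k(k+2\sigma_j)|\ge c_1k^2$ for all $k\ne0$. Hence \eqref{omega} holds with $\kappa=c_1/2$ for $0<|\hbar|\le c_1/(4N)$. By Proposition~\ref{main}, $|w_\bk|\le C^N$ on this punctured disc. So the numerator in Lemma~\ref{poles} contains no negative powers of $\hbar$, and
\begin{equation}\label{taylor}
w_\bk=\sum_{l\ge0}w_\bk^{(l)}\hbar^l,\qquad|w_\bk^{(l)}|\le C^N(4N/c_1)^l .
\end{equation}
The $w^{(l)}_\bk$ are polynomial in $\theta$ and rational in $\sigma$. The series $\hW_l=\sum_\bk w^{(l)}_\bk\bq^\bk$ converge in a common polydisc, uniformly in the momenta.

\emph{Values of $\hbar$ satisfying \eqref{adm}.} We claim that again $|w_\bk|\le C^N$. Let $\varkappa(\zeta)$ be the minimum of $1$ and the distance from $\zeta$ to the rays $\pm(r+\hbar\mathbb R_{\ge0})$, $r\ge1$. For $\sigma'$ in a bounded set and $k\ne0$, $m\ge0$, we have
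\[
|k(k+2\sigma'_j)+\hbar m|\ge\max\Bigl\{\varkappa(2\sigma_j'),\ (k^2+|\hbar|m)\sin\tfrac\gamma2-C|k|\Bigr\}.
\]
Use the first bound when $k^2+|\hbar|m$ is below a large constant, and the second otherwise. This gives \eqref{omega} at $\sigma'$ with $\kappa=C^{-1}\min_j\varkappa(2\sigma'_j)$. By Proposition~\ref{main},
\[
\ln|w_\bk(\sigma')|\le CN\Bigl(1+\sum_j\ln\frac1{\varkappa(2\sigma'_j)}\Bigr).
\]
The mean of the right side over the torus $|2\sigma'_j-2\sigma_j|=\eta$ is at most $CN$. Indeed, only boundedly many rays come within distance $1$ of each circle, and the logarithm of the distance to a line has bounded mean on a circle of radius $\eta$.

Consider the points $\zeta=\pm(r+s\hbar)$ with $|\zeta-2\sigma_j|\le\eta$. For each of them $s|\hbar|\ge\eta$, so its multiplicity in Lemma~\ref{poles} is at most $N|\hbar|/\eta$. Multiply $w_\bk$ by the corresponding powers of $2\sigma_j'-\zeta$ to obtain a holomorphic function on the closed polydisc. The sub-mean value inequality for the logarithm of its modulus gives
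\[
\ln|w_\bk(\sigma)|\le CN+\frac{N|\hbar|}\eta\sum_j\sum_\zeta\ln\frac\eta{|2\sigma_j-\zeta|}.
\]
The points $\zeta$ lie on boundedly many arithmetic progressions with step $\hbar$. In each progression, the point nearest to $2\sigma_j$ contributes at most $M/|\hbar|$ to the sum, by \eqref{adm}. The $(i+1)$-st nearest is at distance at least $i|\hbar|/2$. So the remaining points contribute at most $\sum_{i\ge1}\ln^+\frac{2\eta}{i|\hbar|}\le\frac{2\eta}{|\hbar|}$. This proves the claim.

\emph{Conclusion.} The claim shows that $\hbar\ln\hF$ converges in a fixed polydisc. Hence $\hF$ converges there and has no zeros. Put $y=4N|\hbar|/c_1$. Then
\[
\Bigl|w_\bk-\sum_{l<L}w^{(l)}_\bk\hbar^l\Bigr|\le3C^N(2y)^L .
\]
For $y\le\frac12$ this follows by summing the tail of \eqref{taylor}. For $y>\frac12$ it follows by bounding each term on the left separately. Since $N^L\le L!\,e^N$, summation over $\bk$ gives \eqref{gevrey} for sufficiently small $q_*$.

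Finally, let all $|\operatorname{Re}\sigma_j|<\frac12$. For $\arg\hbar$ in a closed interval slightly larger than $[-\frac\pi2,\frac\pi2]$, the rays stay at a positive distance from the points $2\sigma_j$. So \eqref{adm} holds, with a suitable $M$, throughout a sector of opening greater than $\pi$. By Watson's theorem \cite{Hardy}, a function holomorphic in such a sector and satisfying \eqref{gevrey} is the Borel sum of its asymptotic series. \qed

\section{Application to Heun equations}\label{s4}

In this section, limits $\hbar\to0$ of series are taken coefficient by coefficient. We use two consequences of Section~\ref{s3}, valid for any number of points and for $2\sigma_j\notin\Z$. Each $w_\bk$ is holomorphic in $\hbar$ and the momenta near $\hbar=0$. The series $\hW_0$ is holomorphic in the momenta and in small $\bq$.

\subsection{Accessory parameters}

Let $1\le j\le d$. By Lemma~\ref{fusion}(b), $\Psi_j[\phi^\infty_\ep]$ is a block with $n+1$ points. Its additional external momentum is $\frac12+\hbar$, and the two adjacent internal momenta are $\sigma_j-\frac{\ep\hbar}2$ and $\sigma_j$. If these three values are replaced by $\frac{1+\hbar}2$, $\sigma_j$, $\sigma_j$, the additional vertex operator becomes the identity and the block becomes $\F$.

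The two sets of parameters differ by $O(\hbar)$. Therefore $\ln(\Psi_j[\phi^\infty_\ep]/\F)$ tends to a directional derivative, with respect to the momenta, of the quasiclassical block with $n+1$ points. By Theorem~\ref{A} the limit is a convergent series:
\begin{equation}\label{floq}
\frac{\Psi_j[\phi^\infty_\ep]}{\F}\longrightarrow\psi^{(j)}_\ep=t_j^{\ep\sigma_j}z^{\frac12-\ep\sigma_j}\,(1+\cdots),
\end{equation}
where the dots stand for a convergent power series in $t_j/z$, $z/t_{j+1}$ and the $q_i$ with $i\ne j$. For $n=4$, Floquet solutions were extracted from degenerate blocks in this way in \cite{PP}.

Divide \eqref{bpz} by $\F$ and let $\hbar\to0$. The terms $\hbar t_k\partial_{t_k}(\Psi/\F)$ tend to zero, and we obtain
\[
\psi''+\left[\frac{\delta_0}{z^2}+\sum_{k=1}^{d+1}\left(\frac{\delta_k}{(z-t_k)^2}+\frac{t_k\partial_{t_k}\W}{z(z-t_k)}\right)\right]\psi=0
\]
for $\psi=\psi^{(j)}_\pm$. By homogeneity, $\sum_{k\ge1}t_k\partial_{t_k}\W=\delta_\infty-\sum_{k=0}^{d+1}\delta_k$. At $t_1=1$ the equation is therefore \eqref{ode} with $\E_k=t_k\partial_{t_k}\W$. For small $\bq$, the series \eqref{floq} converge in an annulus separating $t_j$ from $t_{j+1}$, and their multipliers are $-e^{\mp2\pi i\sigma_j}$. This proves Theorem~\ref{B}(i).

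\subsection{Connection matrices}

By Lemma~\ref{fusion}(a,b), the block $\Psi_{j+1}[\phi^0_\ep]$ is obtained from $\Psi_j[\phi^\infty_\ep]$ by the shift $\sigma_j\to\sigma_j+\frac{\ep\hbar}2$. This shift multiplies $\F$ by a factor that tends to $\exp(\frac\ep2\partial_{\sigma_j}\W)$. Hence
\begin{equation}\label{floq2}
\frac{\Psi_{j+1}[\phi^0_\ep]}{\F}\longrightarrow e^{\frac\ep2\partial_{\sigma_j}\W}\psi^{(j)}_\ep,\qquad1\le j\le d.
\end{equation}

\begin{lemma}\label{limAB}
For each $1\le j\le d+1$, the series $A/\hF$ and $B/\hF$ have limits $\mathsf a$ and $\mathsf b$ as $\hbar\to0$. Given $R>1$, these limits are holomorphic for $1/R<|x|<R$ and small $\bq$. For $j=1$, $\mathsf a$ and $\mathsf b/x$ extend holomorphically to $|x|<R$. For $j=d+1$, $\mathsf a$ and $\mathsf b$ extend holomorphically to $|x|>1/R$, including $\infty$.
\end{lemma}

\begin{proof}
For $j\le d$, apply \eqref{AB} to $\phi^\infty_\pm$ and solve for $A/\hF$ and $B/\hF$ as in \eqref{solve}. The determinant has constant term $2\sigma_j\ne0$. By \eqref{floq}, the solutions tend to convergent power series in $1/x$, $xq_j$ and the remaining $q_i$. For $j=d+1$, argue in the same way with $\phi^0_\pm$ and \eqref{floq2}, in the variables $x$, $q_d/x$ and the remaining $q_i$.

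The restrictions \eqref{support} survive division by $\hF$ and passage to the limit. So the coefficient of $x^p\bq^\bk$ in $\mathsf a$ or $\mathsf b$ vanishes unless $-k_{j-1}\le p\le k_j$, and it is therefore $O(C^{|\bk|})$. Together with \eqref{support}, this gives all the assertions.
\end{proof}

Assume that all $2\theta_k\notin\Z$. Then the solutions $\phi^0_\ep,\phi^1_\ep,\phi^\infty_\ep$ are holomorphic in $\hbar$ at $0$, and we keep the same symbols for their values there. For a solution $\phi$ of \eqref{hyp} with $\hbar=0$, put
\[
I_j\phi=t_j^{1/2}\bigl(\mathsf a\,\phi+\mathsf b\,(x-1)\phi'\bigr).
\]
For each of the six Frobenius solutions, $\Psi_j[\phi]/\F$ tends to $I_j\phi$ at each order in $\bq$, and so do the coefficients of its local expansion. Thus \eqref{floq} and \eqref{floq2} give, for the column vectors,
\begin{equation}\label{glue}
I_j\phi^\infty=\psi^{(j)}=\mathsf T_j\,I_{j+1}\phi^0,\qquad1\le j\le d.
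\end{equation}
For large $R$, every $I_j$ therefore sends a basis to solutions of \eqref{ode} on some open set. By linearity and analytic continuation, it sends all solutions to solutions.

By Lemma~\ref{limAB}, the solutions $I_1\phi^0_\ep$, $I_j\phi^1_\ep$ and $I_{d+1}\phi^\infty_\ep$ have pure exponents at $0$, $t_j$ and $\infty$ respectively. By parts (a), (c) and (b) of Lemma~\ref{fusion}, their leading coefficients are the limits of
\[
\F|_{\theta_0\to\theta_0+\ep\hbar/2}\,/\F,\qquad\F|_{\theta_j\to\theta_j+\ep\hbar/2}\,/\F,\qquad\F|_{\theta_\infty\to\theta_\infty-\ep\hbar/2}\,/\F .
\]
Consequently
\begin{equation}\label{ends}
\psi^{[0]}=\mathsf T_0\,I_1\phi^0,\qquad I_j\phi^1=\mathsf T(-\partial_{\theta_j}\W)\,\psi^{[j]},\qquad I_{d+1}\phi^\infty=\mathsf T_{d+1}\psi^{[\infty]}.
\end{equation}

At $\hbar=0$ we have
\[
\phi^0_+=x^{\frac12-\alpha}(1-x)^{\frac12-\theta}\,{}_2F_1\bigl(\tfrac12-\alpha-\theta+\beta,\tfrac12-\alpha-\theta-\beta;1-2\alpha;x\bigr),
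\]
and $\phi^0_-$ is obtained by $\alpha\to-\alpha$. The classical connection formulas for ${}_2F_1$ give $\phi^0=\mathsf F_j\phi^1=\mathsf G_j\phi^\infty$ in the upper half-plane. Apply $I_j$ and combine the result with \eqref{glue} and \eqref{ends}. This yields \eqref{conn}. Both sides of \eqref{trieste} are holomorphic in $\theta_2,\dots,\theta_{d+1},\theta_\infty$, so the restriction on these momenta can be dropped there. Theorem~\ref{B} is proved. \qed

\subsection{Analytic continuation}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $\mathcal X$ be the connected manifold of triples $(t,\E,\theta)$, where $t$ lies in the universal cover of the configuration space and all $2\theta_k\notin\Z$. The connection matrices, and the traces $\tau_j$ of the monodromies in Theorem~\ref{B}(i), are holomorphic on $\mathcal X$.

By Theorem~\ref{B}(i), the composition $\sigma\mapsto\E\mapsto\tau$ is $\tau_j=-2\cos2\pi\sigma_j$, which is locally invertible. So the equations considered in Theorem~\ref{B} fill an open subset of $\mathcal X$, and
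\[
\det(\partial\tau/\partial\E)\prod_j(\tau_j^2-4)\not\equiv0.
\]
Remove the zeros of this function, and pass to the connected covering $\tilde{\mathcal X}$ of the complement on which the $\sigma_j$ are single-valued. Then $(t,\sigma,\theta)$ are local coordinates on $\tilde{\mathcal X}$, and $\W$ is defined on an open subset of it.

Formulas \eqref{conn} can be solved for the exponentials of the derivatives of $\W$. Indeed, ratios of entries of the connection matrix for $j=1$ give $e^{\partial_{\theta_0}\W}$ and $e^{\partial_{\theta_1}\W}$. Once $\mathsf T_0,\dots,\mathsf T_{j-2}$ are known up to sign, the $j$-th matrix gives $e^{\partial_{\sigma_{j-1}}\W}$ and $e^{\partial_{\theta_j}\W}$ in the same way. The last formula gives $e^{\partial_{\theta_\infty}\W}$. All these exponentials thus extend to nonzero meromorphic functions on $\tilde{\mathcal X}$, while $\partial_{t_k}\W=\E_k/t_k$ is holomorphic.

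Remove the zeros and poles of these functions and of the gamma factors in \eqref{conn}. What remains is connected, and its projection to $\mathcal X$ has full measure. All first derivatives of $\W$ continue along every path in it. Hence so does $\W$, and the identities persist.
\end{proof}

For the rest of this section let $n=4$, $q=1/t_2$ and $\sigma=\sigma_1$. Writing $\E_2=\theta_2^2-\theta_\infty^2+\omega^2-\frac14$, we bring \eqref{ode} to the form
\begin{equation}\label{heun}
\psi''+\left[\frac{\delta_0}{z^2}+\frac{\delta_1}{(z-1)^2}+\frac{\theta_0^2+\theta_1^2-\omega^2-\frac14}{z(z-1)}+U(z)\right]\psi=0,\qquad U=\frac{\delta_2q^2}{(1-qz)^2}-\frac{q\,\E_2}{z(1-qz)}.
\end{equation}
The relation $\E_2=t_2\partial_{t_2}\W$ becomes $\omega^2=\sigma^2-q\partial_q\hW_0$.

One might hope that Theorem~\ref{A} holds in the whole unit disc $|q|<1$. This is false.

\begin{prop}\label{radius}
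If $\delta_0\ne\delta_1$ and $\delta_2\ne\delta_\infty$, the radius of convergence of $\hW_0$ tends to $0$ as $\sigma\to\frac12$.
\end{prop}

\begin{proof}
Let $\tau(q,\omega^2)$ be the trace of the monodromy of \eqref{heun} along $|z|=\frac32$. It is holomorphic for $|q|<\frac12$, and $\tau(0,\omega^2)=-2\cos2\pi\omega$. Choose $r>0$ so small that $\tau-2$ is bounded away from $0$ for $|q|\le r$ and $|\omega^2-\frac14|=\frac12$.

Suppose that, after decreasing $r$, the series $\hW_0$ converges in $|q|<r$ for a sequence of values $\sigma\to\frac12$. By Theorem~\ref{B}(i), $\tau(q,\omega^2(q))=-2\cos2\pi\sigma$ in this disc, and the right side tends to $2$. So eventually $\omega^2(q)$ cannot reach the circle $|\omega^2-\frac14|=\frac12$, and it stays inside. Cauchy's inequality then bounds the coefficient of $q$ in $\hW_0$. But this coefficient is
\[
\frac{(\delta_\sigma-\delta_0+\delta_1)(\delta_\sigma-\delta_\infty+\delta_2)}{2\delta_\sigma},\qquad\delta_\sigma=\tfrac14-\sigma^2,
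\]
which tends to infinity.
\end{proof}

\subsection{Confluent Heun equations}

Fix $\mu,\nu\in\mathbb C$ and substitute
\begin{equation}\label{confl}
q=\lambda/\Lambda,\qquad\theta_2^2=\mu^2\Lambda^2,\qquad\theta_\infty^2=\mu^2\Lambda^2-\nu\Lambda .
\end{equation}
The limit of $\hF$ as $\Lambda\to\infty$ is the irregular block $\hF^{\rm irr}(\lambda)$ of \cite{G}.

\begin{thm}\label{D}
Let $2\theta_0,2\theta_1,2\sigma\notin\Z$. The series $\W^{\rm irr}(\lambda)=\lim_{\hbar\to0}\hbar\ln\hF^{\rm irr}$ exists and converges for small $\lambda$. Consider \eqref{heun} with
\[
U=-\mu^2\lambda^2-\frac{\nu\lambda}z,\qquad\omega^2=\sigma^2-\lambda\partial_\lambda\W^{\rm irr}.
\]
For small $\lambda$, its monodromy around $0$ and $1$ has eigenvalues $-e^{\pm2\pi i\sigma}$, and its Frobenius bases at $0$ and $1$ are related by \eqref{trieste} with $\W$ replaced by $\W^{\rm irr}$.
\end{thm}

The confluent equation of \cite{LN} is the case $(\mu,\nu)=(\frac12,\theta_*)$. The reduced confluent one is the case $(\mu,\nu)=(0,1)$, the parameter called $\omega^2$ there being our $\omega^2-\lambda$.

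\begin{proof}
The coefficient of $q^k$ in $\hF$ depends on $\Lambda$ only through the matrix elements
\[
\langle\theta_\infty|V_{\theta_2}(1)L_{-m_1}\cdots L_{-m_l}|\sigma\rangle=\prod_{i=1}^l\Bigl(\Delta(\sigma)+m_i\Delta(\theta_2)-\Delta(\theta_\infty)+\sum_{i'>i}m_{i'}\Bigr),\qquad\sum_im_i=k.
\]
The $i$-th factor has degree at most $\min(m_i,2)$ in $\Lambda$. Hence $\Lambda^{-k}w_k$ is a polynomial in $1/\Lambda$ of degree at most $k$. Its coefficients are regular at $\hbar=0$, since this is true of its values. So the limits $\hbar\to0$ and $\Lambda\to\infty$ commute.

By \eqref{taylor}, $|\Lambda^{-k}w^{(0)}_k|\le C^k$ for $|\Lambda|=\frac12$, locally uniformly in $\theta_0,\theta_1,\sigma$. By the maximum principle the same holds for all $|\Lambda|\ge\frac12$. Thus $\hW_0(\lambda/\Lambda)$ is holomorphic for $|1/\Lambda|<2$ and small $\lambda$, and equals $\W^{\rm irr}$ at $1/\Lambda=0$.

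Under \eqref{confl}, the function $zU(z)$ in \eqref{heun} is holomorphic in the same variables for $|z|\le2$, and $U$ equals $-\mu^2\lambda^2-\nu\lambda/z$ at $1/\Lambda=0$. The connection matrix and the trace of the monodromy are therefore holomorphic in $1/\Lambda$ as well. Theorem~\ref{B} gives the required identities for $\Lambda$ near the unit circle, so they also hold at $1/\Lambda=0$.
\end{proof}

\section{Discussion and outlook}\label{s5}

The connection problem for \eqref{ode} is now solved in terms of the quasiclassical block in the linear channel, and this block is an actual limit of Virasoro blocks. In particular, the agreement observed in \cite{LN} at low orders holds at all orders, and the series involved converge.

Several questions are not settled here. Theorem~\ref{C} continues $\W$ to almost every equation, but we have proved the convergence $\hbar\ln\F\to\W$ only in a polydisc, whose size is not explicit. Proposition~\ref{radius} shows that the maximal domain must depend on $\sigma$. It would be interesting to describe this domain.

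The uniform estimate \eqref{gevrey} does not cover negative $\hbar$, that is $c\le1$, because the lower bound \eqref{omega} then fails to be uniform in $N$. We have also not treated other channels or higher genus, for which the formal limit is obtained in \cite{GH}. Our induction uses only one vertex with two external legs, so we expect it to extend to every tree on the sphere. Finally, Stokes data at irregular singular points \cite{BILT} and the strong coupling expansions of \cite{INS} require further work.

\begin{thebibliography}{99}\small
\bibitem{ABT} P. Arnaudo, G. Bonelli, A. Tanzini, \emph{On the convergence of Nekrasov functions}, arXiv:2212.06741.
\bibitem{BPZ} A. A. Belavin, A. M. Polyakov, A. B. Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nucl. Phys. B241 (1984), 333--380.
\bibitem{BDK} M. Be\c{s}ken, S. Datta, P. Kraus, \emph{Semi-classical Virasoro blocks: proof of exponentiation}, JHEP 01 (2020), 109; arXiv:1910.04169.
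\bibitem{BILT} G. Bonelli, C. Iossa, D. Panea Lichtig, A. Tanzini, \emph{Irregular Liouville correlators and connection formulae for Heun functions}, arXiv:2201.04491.
\bibitem{DGP} H. Desiraju, P. Ghosal, A. Prokhorov, \emph{Proof of Zamolodchikov conjecture for semi-classical conformal blocks on the torus}, arXiv:2407.05839.
\bibitem{FM} G. Felder, M. M\"uller-Lennert, \emph{Analyticity of Nekrasov partition functions}, arXiv:1709.05232.
\bibitem{G} D. Gaiotto, \emph{Asymptotically free $\mathcal N=2$ theories and irregular conformal blocks}, arXiv:0908.0307.
\bibitem{GH} M. Gerbershagen, J. Hollweck, \emph{Exponentiation of higher-point and higher-genus Virasoro conformal blocks in the semiclassical limit}, arXiv:2606.18345.
\bibitem{Hardy} G. H. Hardy, \emph{Divergent series}, Oxford University Press, 1949, Chapter VIII.
\bibitem{INS} K. Iwaki, H. Nagoya, A. Shukuta, \emph{Accessory parameter of confluent Heun equations, Voros periods and classical irregular conformal blocks}, arXiv:2605.06079.
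\bibitem{JN} S. Jeong, N. Nekrasov, \emph{Opers, surface defects, and Yang--Yang functional}, arXiv:1806.08270.
\bibitem{KR} V. G. Kac, A. K. Raina, \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.
\bibitem{LeF} B. Le Floch, \emph{Convergence of Nekrasov instanton sum for unitary quivers}, arXiv:2606.31953.
\bibitem{LN} O. Lisovyy, A. Naidiuk, \emph{Perturbative connection formulas for Heun equations}, arXiv:2208.01604.
\bibitem{LLNZ} A. Litvinov, S. Lukyanov, N. Nekrasov, A. Zamolodchikov, \emph{Classical conformal blocks and Painlev\'e VI}, arXiv:1309.4700.
\bibitem{Men} P. Menotti, \emph{Convergence of classical conformal blocks}, arXiv:2512.18666.
\bibitem{NRS} N. Nekrasov, A. Rosly, S. Shatashvili, \emph{Darboux coordinates, Yang--Yang functional, and gauge theory}, arXiv:1103.3919.
\bibitem{PP} M. Pi\k{a}tek, A. R. Pietrykowski, \emph{Solving Heun's equation using conformal blocks}, arXiv:1708.06135.
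\bibitem{PoPo} H. Poghosyan, R. Poghossian, \emph{On 5-point conformal block with level 2 degenerate field insertion and its AGT dual}, arXiv:2504.11921.
\bibitem{T} J. Teschner, \emph{Classical conformal blocks and isomonodromic deformations}, arXiv:1707.07968.
\bibitem{Z} Al. B. Zamolodchikov, \emph{Two-dimensional conformal symmetry and critical four-spin correlation functions in the Ashkin--Teller model}, Sov. Phys. JETP 63 (1986), 1061--1066.
\end{thebibliography}

\end{document}
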